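\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Tm}{Theorem}[section]
\newtheorem{La}[Tm]{Lemma}
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Dn}[Tm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\ep{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title[Riesz bases for Bernoulli convolutions]
{Riesz bases of exponentials for Bernoulli convolutions with rational ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent 0cm
\parskip 5pt

\begin{abstract}
We determine all rational $\rho\in(0,1)$ for which the Bernoulli convolution $\sigma_\rho$ has a Riesz basis of exponentials: it has one if and only if $\rho\le1/2$ and $1/\rho$ is not an odd integer (Theorem \ref{rational}). In particular the middle-fifth Cantor measure has such a basis, although it has no infinite orthogonal family of exponentials. The construction also covers every $\rho\le2/5$ such that neither $\rho$ nor $1/\rho$ is an algebraic integer (Theorem \ref{main}). It gives stable, non-redundant sampling expansions for the Gaussian processes with these spectral measures.
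\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The law of a centered stationary Gaussian process is fixed by its spectral measure. To compute with the process one wants more, namely a series for it whose terms can be read off from the measure. We consider this problem for the {\it Bernoulli convolutions} $\sigma=\sigma_\rho$, $0<\rho<1$. Here $\sigma_\rho$ is the distribution of $\sum_{j\ge1}\pm\rho^j$ with independent fair signs, so that
\[
\widehat\sigma(t)=\int_\R e_t(u)\,d\sigma(u)=\prod_{j=1}^\infty\cos(\rho^jt),\qquad e_t(u)=e^{itu}.
\]
When $1/\rho$ is an even integer, Jorgensen and Pedersen \cite{JP} found an orthonormal basis $(e_\lambda)_{\lambda\in\Lambda}$ of $\mathbf L_2(d\sigma)$. Alpay, Jorgensen and Levanony \cite{AJL} used it to write the process with covariance $\widehat\sigma(t-s)$ as
\begin{equation}\label{AJL}
W_\sigma(t)=\sum_{\lambda\in\Lambda}\widehat\sigma(t-\lambda)Z_\lambda,
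\end{equation}
where the $Z_\lambda=W_\sigma(\lambda)$ are independent, and they built a stochastic calculus on this formula. By a theorem of Dai \cite{Dai}, no other value of $\rho$ admits an orthonormal basis of exponentials.

Orthogonality is more than such an expansion needs. Call a family $(x_i)$ in a Hilbert space {\it $C$-Riesz} if
\[
C^{-2}\sum|c_i|^2\le\Big\|\sum c_ix_i\Big\|^2\le C^2\sum|c_i|^2
\]
for all finite sums. A {\it Riesz basis} is a complete family which is $C$-Riesz for some $C$. The family $(e_\lambda)_{\lambda\in\Lambda}$ is a Riesz basis exactly when the samples $W_\sigma(\lambda)$ span the process and have a bounded and boundedly invertible covariance matrix. A weaker requirement, which permits redundant samples, is that it be a {\it Fourier frame}, that is, that $\sum_\lambda|\ip f{e_\lambda}|^2$ be comparable to $\|f\|^2$.

The question whether a Cantor measure without an orthonormal basis of exponentials can have a Fourier frame or a Riesz basis goes back to Strichartz \cite{Str}; see \cite{HLL,DEL}. He, Lai and Lau \cite{HLL} gave the first singular continuous measure with a Riesz basis and no orthonormal basis, by convolving a spectral measure with a discrete one. They noted that no self-similar example was known. Lai and Wang \cite{LW} obtained frames for non-spectral Cantor measures whose ratios change from level to level. Dutkay, Emami and Lai \cite{DEL} constructed Riesz sequences of maximal Beurling dimension. Feng and Yi \cite{FY} recently found a non-spectral self-similar measure with a Fourier frame; it is absolutely continuous.

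For non-spectral Bernoulli convolutions the published results are negative. There is no Fourier frame when $1/\rho$ is an odd integer, by de Dios Pont, Liehr and Taylor \cite{DLT} and, independently, Fu, Song and Wang \cite{FSW}. There is none when $\rho>1/2$, by Wang and Tang \cite{WT}; see also \cite{Wang}. We show that among rational ratios these are the only obstructions, even to a Riesz basis.

\begin{Tm}\label{rational}
Let $\rho\in(0,1)$ be rational. The following are equivalent:

$(i)$ $\mathbf L_2(d\sigma_\rho)$ has a Riesz basis $(e_\lambda)_{\lambda\in\Lambda}$ with $\Lambda\subset\R$;

$(ii)$ $\mathbf L_2(d\sigma_\rho)$ has a Fourier frame;

$(iii)$ $\rho\le1/2$ and $1/\rho$ is not an odd integer.
\end{Tm}

The simplest new case is the middle-fifth Cantor measure $\sigma_{2/5}$, which has no infinite orthogonal family of exponentials \cite{HL}. The equivalence of $(i)$ and $(ii)$ fails for Lebesgue measure on bounded sets. There frames always exist and Riesz bases need not \cite{KNO}, even for a disk \cite{OC,Wan}.

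The positive part of Theorem \ref{rational} is contained in the following result.

\begin{Tm}\label{main}
Let $0<\rho<1/2$ and assume:

{\rm (A1)} neither $\rho$ nor $1/\rho$ is an algebraic integer;

{\rm (A2)} $\rho$ is not a root of a nonzero polynomial with coefficients in $\{0,\pm1,\pm2,\pm3\}$.

Then $\mathbf L_2(d\sigma_\rho)$ has a Riesz basis $(e_\lambda)_{\lambda\in\Lambda}$ with $\Lambda\subset\R$. If $\rho\le2/5$, or if $\rho$ is rational, then {\rm (A2)} follows from {\rm (A1)}.
\end{Tm}

The basis is built in finite blocks. Each block must fill the part of a finite-dimensional space that the earlier blocks left uncovered, and must avoid the part they covered. We have no description of these parts, so we need a block for an {\it arbitrary} subspace, with constants independent of the dimension. This is Proposition \ref{block}.

The difficulty is that there are few exponentials to choose from. On the first $m$ digits, $e_t$ is a tensor product governed by the angles $2t\rho,\dots,2t\rho^m$, and for rational $\rho$ these fill only a circle in the $m$-torus. Three ideas overcome this. Widely spaced digits can be controlled independently, and they serve as an auxiliary memory. An identity for Riesz products allows a function of the first $m$ digits to be moved into this memory in four steps, for every $m$. Once it is there, eight more steps test whether it belongs to a given subspace.

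The steps are combined by the clock construction of Feynman and Kitaev \cite{KSV}. The test is modelled on the constant-depth quantum circuits of Nehoran, Slote and Yuen \cite{NSY}. We prove what we use of both. Frequencies are selected with the theorem of Marcus, Spielman and Srivastava \cite{MSS}, which was applied to exponentials in \cite{NOU,DEL}.

Section \ref{space} fixes notation. In Section \ref{Tw} we construct operators which are limits of averages of exponentials, and in Section \ref{select} we extract Riesz sequences from them. Section \ref{three} contains three finite-dimensional lemmas, which are combined in Section \ref{kernel}. The two theorems are proved in Section \ref{proofs}. We return to Gaussian processes in Section \ref{process} and end with some remarks.

\section{The space $\mathbf L_2(d\sigma)$ as a tensor product}\label{space}

Until the end of the proof of Theorem \ref{main}, $\rho<1/2$ satisfies (A1) and (A2). Condition (A1) says that in a nonzero integer polynomial vanishing at $\rho$, the highest and the lowest nonzero coefficients both have modulus at least $2$. We write $[x]$ for the operator $f\mapsto\ip fx x$.

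Each point of the support $K$ of $\sigma$ has a unique expansion $u=\sum u_j\rho^j$ with digits $u_j=\pm1$. Thus $H=\mathbf L_2(d\sigma)$ is an infinite tensor product of copies of $\C^2$. In the $j$-th copy we use the orthonormal basis $\ket0=1$, $\ket1=iu_j$. Let $V_n$ be the space of functions of the first $n$ digits and $P_n$ the orthogonal projection onto it. A vector is {\it real} if its coordinates in the product basis are real. A subspace is real if it is spanned by real vectors.

Let $\T=\R/2\pi\Z$. For $\phi\in\T^n$ put
\[
v_\phi=\bigotimes_{j=1}^n\Big(\cos\frac{\phi_j}2\ket0+\sin\frac{\phi_j}2\ket1\Big)=\prod_{j=1}^ne^{i\phi_ju_j/2}.
\]
This unit vector is defined up to a sign, which we fix arbitrarily. Every $e_t$ is real, and with $\phi(t)=(2t\rho^j)_{j\le n}$ we have
\begin{equation}\label{factor}
|\ip f{e_t}|=|\ip f{v_{\phi(t)}}|\,|\widehat\sigma(\rho^nt)|,\qquad f\in V_n.
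\end{equation}
Salem's theorem \cite{Sal} states that $\widehat\sigma$ vanishes at infinity when $1/\rho$ is not a Pisot number. By (A1) and \eqref{factor},
\begin{equation}\label{weak}
e_t\longrightarrow0\quad\text{weakly as }|t|\to\infty.
\end{equation}

Let $X_n$ be the closure of $\{\phi(t):t\in\R\}$ in $\T^n$. It is a compact group, and the character $e^{ic\cdot\phi}$, $c\in\Z^n$, is trivial on it if and only if $\sum c_j\rho^j=0$. All Haar measures have mass one. By (A2),
\begin{equation}\label{three-deg}
\int_{X_n}p(\phi)\,d\phi=\int_{\T^n}p(\phi)\,d\phi
\end{equation}
for every trigonometric polynomial $p$ of degree at most $3$ in each variable. Since $[v_\phi]$ has degree one in each variable, $2^n\int_{X_n}[v_\phi]\,d\phi$ is the identity of $V_n$.

We need one geometric fact. See \cite{EKM} for general results of this kind.

\begin{La}\label{translate}
If $\sigma(K+s)>0$, then $s$ is a finite sum $2\sum_{j\ge1}a_j\rho^j$ with $a_j\in\{0,\pm1\}$.
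\end{La}

{\bf Proof:} For $x\in K$ let $I_n(x)$ be the convex hull of the level $n$ cylinder containing $x$. The longest gap of $K$ in $I_n(x)$ has length $g_n=g_0\rho^n$, where $g_0=2\rho(1-2\rho)/(1-\rho)$. Distinct intervals of level $n$ are at distance at least $g_{n-1}$.

Let $A=K\cap(K+s)$. By martingale convergence there is $x\in A$ with $2^n\sigma(A\cap I_n(x))\to1$. Put $y=x-s\in K$, and suppose that $x_{n+1}\ne y_{n+1}$. Write $I_n(x)=[a,b]$. Then $I_n(y)+s=[a+z,b+z]$, where $z=\sum_{j>n}(x_j-y_j)\rho^j$ and $g_n\le|z|\le b-a$. By symmetry let $z>0$.

The interval $(a+z-g_{n-1},a+z)$ misses $K+s$. Either it contains $[a,a+g_n)$, or it lies in $[a,b]$ and exceeds every gap of $K$ there in length by at least $g_{n-1}-g_n$. In both cases it contains a subcylinder of $I_n(x)$ of level $n+k$, where $k$ depends only on $\rho$. Thus $2^n\sigma(A\cap I_n(x))\le1-2^{-k}$. This can hold for only finitely many $n$, so $x$ and $y$ differ in finitely many digits.
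\qed

\section{The operators $T_w$}\label{Tw}

For a finite positive measure $\nu$ on $\R$ let $S_\nu=\int[e_t]\,d\nu(t)$. This is a positive compact operator in $H$. For a finite set $\Gamma$ we write $S_\Gamma=\sum_{\lambda\in\Gamma}[e_\lambda]$.

\begin{Dn}
An operator in $H$ is {\rm attainable} if it is the weak limit of a bounded sequence $S_{\nu_l}$, where $\nu_l(J)\to0$ for every bounded interval $J$.
\end{Dn}

\begin{Pn}\label{equi}
For every continuous $w\ge0$ on $\T^m$ there is an attainable operator $T_w$ such that
\begin{equation}\label{Twf}
\ip{T_wf}f=2^n\int_{X_n}w(\phi_1,\dots,\phi_m)|\ip f{v_\phi}|^2\,d\phi,\qquad f\in V_n,\ n\ge m.
\end{equation}
In particular $0\le T_w\le\|w\|_\infty I$.
\end{Pn}

{\bf Proof:} Choose a Schwartz function $\theta\ge0$ such that $\widehat\theta(u)=\int e^{iut}\theta(t)dt$ is nonnegative, is supported in $[-g_0,g_0]$, and satisfies $\iint\widehat\theta(x-y)\,d\sigma(x)d\sigma(y)=1$. Put
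\[
d\nu_l(t)=(2\rho)^l\theta(\rho^lt)\,dt.
\]
These measures tend to zero on bounded intervals. The kernel of $S_{\nu_l}$ is $2^l\widehat\theta(\rho^{-l}(x-y))$. An interval of length $2g_l<g_{l-1}$ meets at most one cylinder of level $l$. So Schur's test gives $\|S_{\nu_l}\|\le\|\widehat\theta\|_\infty$. For the same reason the quantity
\[
\int e^{ist}\widehat\sigma(t)^2\,d\nu_l(t)=2^l\iint\widehat\theta\big(\rho^{-l}(x-y+s)\big)\,d\sigma(x)d\sigma(y)
\]
equals $1$ for $s=0$, and in general is at most
\[
\|\widehat\theta\|_\infty\,\sigma\{y:{\rm dist}(y,K+s)\le g_l\}.
\]
Hence it tends to zero when $\sigma(K+s)=0$. By Lemma \ref{translate} this holds for every nonzero $s\in2\Z[1/\rho]$, since otherwise $\rho$ would be an algebraic integer.

The image of $\nu_l$ under $t\mapsto t'=\rho^nt$ is $2^n\nu_{l-n}$. A nontrivial character of $X_n$, evaluated at $\phi(t)$, equals $e^{ist'}$ with $0\ne s\in2\Z[1/\rho]$. So the image of $2^{-n}\widehat\sigma(\rho^nt)^2d\nu_l(t)$ under $t\mapsto\phi(t)$ converges weakly to Haar measure on $X_n$. By \eqref{factor}, the quadratic forms of the uniformly bounded operators associated with $w(\phi(t))\,d\nu_l(t)$ converge on each $V_n$ to \eqref{Twf}.
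\qed

We now adjoin the auxiliary memory. Let $Q_k=(\C^2)^{\otimes k}$. We call its factors {\it bits} and index its standard basis by binary words. We identify $f\in V_m$ with $f\otimes\ket{0\cdots0}\in V_m\otimes Q_k$.

\begin{Dn}
$\mathcal C_{m,k}$ is the convex cone of operators in $V_m\otimes Q_k$ generated by the $[v_\phi]$ with $\phi\in X_m\times\T^k$. We put $\mathcal C_m=\mathcal C_{m,0}$.
\end{Dn}

These cones are closed. If $A\in\mathcal C_m$ and $x\in Q_k$ is a tensor product of real vectors, then $A\otimes[x]\in\mathcal C_{m,k}$.

\begin{Pn}\label{realize}
Let $B\in\mathcal C_{m,k}$ and $\eta>0$. There are an isometry $\iota:V_m\otimes Q_k\to H$, equal to the identity on $V_m$, and an attainable operator $T$ such that
\[
\|T\|\le\|B\|+\eta,\qquad\|T\iota-\iota B\|\le\eta.
\]
\end{Pn}

{\bf Proof:} Point masses on $X_m\times\T^k$ are weak limits of nonnegative polynomial densities. So we may assume that
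\[
B=2^{m+k}\int_{X_m\times\T^k}w(\phi)[v_\phi]\,d\phi,
\]
where $w\ge0$ is a trigonometric polynomial on $\T^{m+k}$. For a large integer $d$, let $\iota$ place the $i$-th bit at the digit $j_i=m+id$, and put the constant function at all remaining digits beyond $m$. Regard $w$ as a function of $\phi_1,\dots,\phi_m,\phi_{j_1},\dots,\phi_{j_k}$. Let $\widetilde B$ act as $B$ on these digits and as the identity on the others. Then $\widetilde B\iota=\iota B$.

STEP 1: {\it Fix $M$. For large $d$ we have $T_w=\widetilde B+\sum_{i=1}^bE_i$, where $b$ and the norms $\|E_i\|$ are bounded in terms of $w$ alone. Moreover $E_if=E_i(1_{O_i}f)$, where $O_i\subset K$ is obtained by fixing the digits in a set $J_i\subset(m,m+d)$ of $M$ elements.}

Extend $w\mapsto T_w$ by linearity. Call a finite sum $\sum_{j\ge1}a_j\rho^j$ with $a_j\in\{0,\pm1\}$ an {\it expansion} of its value. By (A2) a number has at most one expansion. By \eqref{Twf}, a monomial $e^{ic\cdot\phi}$ gives the zero operator unless $s=\sum c_j\rho^j$ has an expansion $(a_j)$. In that case it gives $\bigotimes_jN_{a_j}$. Here $N_0=I$, and $N_{\pm1}$ are the two operators which send the indicator of one digit value to that of the other and annihilate the latter.

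Write $s=s'+\sum_ic_{j_i}\rho^{j_i}$, where $s'=\sum_{j\le m}c_j\rho^j$. The monomial contributes to $\widetilde B$ exactly when $s'$ has an expansion supported in $[1,m]$ and all $|c_{j_i}|\le1$. Its contributions to $\widetilde B$ and $T_w$ then agree. It remains to consider a monomial which does not contribute to $\widetilde B$. We claim that for large $d$ an expansion of $s$, if there is one, has at least $M$ nonzero digits in $(m,m+d)$. This will prove the step.

Suppose that for infinitely many $d$ there is an expansion $(a_j)$ with fewer. Along a subsequence each $a_j$ is eventually constant, while $s\to s'$. So $s'$ has an expansion $(a_j')$. It is supported in $[1,m]$, because $\rho$ is not an algebraic integer. The polynomial
\[
\sum_{j\le m}a_j'x^j+\sum_ic_{j_i}x^{j_i}-\sum_ja_jx^j
\]
vanishes at $\rho$. It is nonzero, since the monomial does not contribute to $\widetilde B$. By (A1) its lowest coefficient has modulus at least $2$, so its index is at most $m$ or is one of the $j_i$. The next $d-1$ coefficients have modulus at most $2$, and all coefficients are bounded in terms of $w$. Hence $2\le2\rho/(1-\rho)+O(\rho^d)$, which is false for large $d$.

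STEP 2: {\it A cutoff removes the terms $E_i$.}

Below, $o(1)$ refers to $M\to\infty$ with $w$ fixed. Put
\[
\alpha_i(\phi)=\frac1M\sum_{j\in J_i}\cos\phi_j,\qquad h=\prod_{i=1}^b\min(1,4\alpha_i^2),\qquad T=T_{wh}.
\]
Let $n$ be large and let $z$ be a unit vector in the range of $\iota$. The probability density $2^n|\ip z{v_\phi}|^2$ depends on the variables in $J_i$ only through the factor $\prod_{j\in J_i}(1+\cos\phi_j)$. By \eqref{three-deg}, the integral of $(\alpha_i-\frac12)^2$ against it is $1/(4M)$. Since $0\le1-h\le4\sum_i|\alpha_i-\frac12|$, we get $\ip{T_{w(1-h)}z}z=o(1)$. As $0\le T_{w(1-h)}\le\|w\|_\infty I$, this gives $\|T_{w(1-h)}\iota\|=o(1)$. Also $\|E_i\iota\|\le2^{-M/2}\|E_i\|$. Therefore $\|T\iota-\iota B\|=o(1)$.

To bound $T$, write a unit vector $f\in V_n$ as $f_0+\sum_{i=1}^bf_i$ with disjoint supports, where $f_i$ is supported in $O_i$ and $f_0$ vanishes on all the $O_i$. Then
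\[
\ip{Tf_0}{f_0}\le\ip{T_wf_0}{f_0}=\ip{\widetilde Bf_0}{f_0}\le\|B\|.
\]
For $i\ge1$ the function $|\ip{f_i}{v_\phi}|^2$ does not depend on the variables in $J_i$. From $h\le4\alpha_i^2$ and \eqref{three-deg} we get $\ip{Tf_i}{f_i}\le2\|w\|_\infty/M$. Hence $\|T^{1/2}f\|\le\|B\|^{1/2}+o(1)$.
\qed

\section{Riesz sequences from attainable operators}\label{select}

A finite family $(x_i)$ has {\it Bessel bound} $b$ if $\sum[x_i]\le bI$, or equivalently if its Gram matrix has norm at most $b$. We use \cite[Corollary 1.5]{MSS} in the following form, obtained from it by scaling and adding short vectors. {\it A finite family with Bessel bound $b$ and $\|x_i\|^2\le\delta$ can be partitioned, for any $q$, into $q$ parts with Bessel bound $(\sqrt{b/q}+\sqrt\delta)^2$.} Put $q_0=2500$.

\begin{La}\label{small}
Let $T$ be attainable with $\|T\|\le1$. Let $P$ be an orthogonal projection of finite rank, $0<\tau\le1$ and $\eta>0$. There is a random finite set $\Gamma\subset\R$, taking finitely many values, such that:

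$(a)$ the Gram matrix of $(e_\lambda)_{\lambda\in\Gamma}$ always lies between $\frac12I$ and $12I$;

$(b)$ $PS_\Gamma P\le12\tau I$ always;

$(c)$ the mean of $PS_\Gamma P$ is within $\eta$ of $\tau q_0^{-1}PTP$ in norm.
\end{La}

{\bf Proof:} Let $S_{\nu_l}\to T$ as in the definition. By \eqref{weak}, after discarding a bounded interval we may assume that $\|Pe_t\|^2\le\tau$ on the supports of the $\nu_l$.

The functions $x\mapsto(\ip{S_{\nu_l}x}x-1)_+$ are continuous on the unit ball of $H$ with its compact weak topology, because the $S_{\nu_l}$ are compact. They are uniformly bounded and tend to zero pointwise. So they tend to zero weakly in the space of continuous functions on the ball. By Mazur's lemma there are convex combinations $\nu$ of the $\nu_l$, with all indices as large as we like, such that $\|S_\nu\|\le3/2$. The map $t\mapsto[e_t]$ is bounded and norm continuous, so we can approximate $\tau\nu$ by a finitely supported measure with rational weights. We obtain an integer $q$ and points $t_i$, possibly repeated, with $\|Pe_{t_i}\|^2\le\tau$ and
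\[
\sum_i[e_{t_i}]\le2\tau qI,\qquad\Big\|\frac1q\sum_i[Pe_{t_i}]-\tau PTP\Big\|\le\eta.
\]
The vectors $e_{t_i}\oplus\tau^{-1/2}Pe_{t_i}$ have squared norms at most $2$ and Bessel bound $4q$. Split them into $q$ parts with Bessel bound $(2+\sqrt2)^2<12$. Each part satisfies $(b)$ and the upper bound in $(a)$.

The lower bound comes from the usual complement argument. If $\mathbf G$ is the Gram matrix of the $e_{t_i}$ in one part, then $12I-\mathbf G$ is the Gram matrix of vectors of squared norm $11$ with Bessel bound $12$. Split these into $q_0$ parts with Bessel bound $(\sqrt{12/q_0}+\sqrt{11})^2<23/2$. On each of the new parts $\mathbf G\ge\frac12I$, and in particular no point is repeated. Let $\Gamma$ be chosen uniformly among the $qq_0$ parts, some of which may be empty.
\qed

\begin{Pn}\label{extract}
For every $\delta>0$ there is a constant $C(\delta)$ with the following property. Let $T$ be attainable with $\|T\|\le1$, let $E\subset H$ be finite dimensional, and let $\eta>0$. Then there is a finite set $\Gamma\subset\R$ such that $(e_\lambda)_{\lambda\in\Gamma}$ is $C(\delta)$-Riesz and, for all $z\in E$,
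\begin{align}
{\rm dist}\big(Tz,{\rm span}\{e_\lambda:\lambda\in\Gamma\}\big)&\le\delta\|z\|,\label{range}\\
\ip{S_\Gamma z}z&\le C(\delta)\ip{Tz}z+\eta\|z\|^2.\label{null}
\end{align}
\end{Pn}

{\bf Proof:} Fix $N$ with $12q_0/\sqrt N\le\delta/2$. Let $L$ be a large integer and $\tau=N/L$. We choose $\Gamma_1,\dots,\Gamma_L$ in turn and let $\Gamma$ be their union.

Let $E_r$ be spanned by $E$, $TE$ and the exponentials with frequencies in $\Gamma_1,\dots,\Gamma_{r-1}$. Let $\Pi_r$ be the projection onto $E_r$. Lemma \ref{small} with $P=\Pi_r$ gives a random set $\Gamma_r$, and with it a random operator
\[
D_r=(\Pi_rS_{\Gamma_r}-\tau q_0^{-1}T)|_E.
\]
Its norm is at most $13\tau$. We can arrange that its mean $\overline D_r$ has norm at most $\tau^2$. Fix a value of $\Gamma_r$ for which the Hilbert--Schmidt inner product of $D_r-\overline D_r$ with $\sum_{i<r}(D_i-\overline D_i)$ has nonpositive real part. With these choices
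\begin{equation}\label{drift}
\Big\|\sum_{r=1}^LD_r\Big\|\le14\tau\sqrt{L\dim E}+L\tau^2,
\end{equation}
which tends to zero as $L\to\infty$.

STEP 1: {\it The Riesz constant depends only on $N$.}

Let $x\in E_r$ and $y=\sum_{\lambda\in\Gamma_r}c_\lambda e_\lambda$. By $(b)$,
\[
2|\ip xy|\le2\sqrt{12\tau}\,\|x\|\,\|c\|\le48\tau\|x\|^2+\tfrac14\|c\|^2.
\]
Together with $(a)$ this gives
\[
(1-48\tau)\|x\|^2+\tfrac14\|c\|^2\le\|x+y\|^2\le(1+48\tau)\|x\|^2+13\|c\|^2.
\]
For $48\tau\le1/2$, iteration shows that the Gram matrix of the whole family lies between $\frac14e^{-96N}I$ and $13e^{48N}I$. In particular the $\Gamma_r$ are disjoint.

STEP 2: {\it Estimates \eqref{range} and \eqref{null} hold for large $L$.}

For $z\in E$ we have
\[
S_\Gamma z=\frac N{q_0}Tz+\sum_rD_rz+\sum_r(I-\Pi_r)S_{\Gamma_r}z.
\]
The terms of the last sum lie in the mutually orthogonal spaces $E_{r+1}\ominus E_r$, and
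\[
\|S_{\Gamma_r}z\|^2\le12\ip{S_{\Gamma_r}z}z\le144\tau\|z\|^2.
\]
So that sum is orthogonal to $z$ and has norm at most $12\sqrt N\|z\|$. Since $S_\Gamma z$ lies in the span of the $e_\lambda$, both estimates follow from \eqref{drift}.
\qed

\section{Three finite-dimensional lemmas}\label{three}

The first lemma will keep a new block of exponentials away from the part of the space which is already finished.

\begin{La}\label{frame}
There is $C_0=C_0(\rho)\ge1$ with the following property. Let $P$ be one of the projections
\begin{equation}\label{list}
I,\qquad I-P_n,\qquad[v_\phi],\qquad I-[v_\phi]\qquad(0\le n<m,\ \phi\in X_m)
\end{equation}
in $V_m$. Then $P\le A\le C_0P$ for some $A\in\mathcal C_m$.
\end{La}

{\bf Proof:} The operators $I$ and $[v_\phi]$ belong to $\mathcal C_m$. Conjugation by the unitary operator of multiplication by $v_\phi$ preserves $\mathcal C_m$ and carries $I-P_0$ to $I-[v_\phi]$. So it suffices to treat $I-P_n$.

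Since $r=\rho/(1-\rho)<1$, there is a smooth function $\Phi$ on $\R$ with $\Phi(x+2)=-\Phi(x)$ and $\Phi=1$ on $[1-r,1+r]$. Write $\Phi(x)=\sum_{l\ {\rm odd}}c_le^{i\pi lx/2}$. The coefficients decrease rapidly, and on $K$ we have
\begin{equation}\label{digit}
u_j=\sum_{l\ {\rm odd}}c_l\,\xi_{j,l},\qquad\xi_{j,l}=\exp\Big(\frac{i\pi l}2\sum_{k\ge0}u_{j+k}\rho^k\Big).
\end{equation}
Let $\Pi_{j,l}$ be the projection of $H$ onto $V_{j-1}\otimes\xi_{j,l}$, and put
\[
A=\sum_{j=n+1}^m\ \sum_{l\ {\rm odd}}|c_l|\,P_m\Pi_{j,l}|_{V_m}.
\]

We first check that $A\in\mathcal C_m$. Let $X'$ be the subgroup of $X_m$ on which the coordinates $j,\dots,m$ vanish. A nonzero $a\in\{0,\pm1\}^{j-1}$ defines a nontrivial character of $X'$. Otherwise, by duality, $\sum_{k<j}a_k\rho^k$ would be an integer combination of $\rho^j,\dots,\rho^m$, contrary to (A1). Hence the average of $[v_{\phi+\psi}]$ over $\psi\in X'$ is $2^{1-j}I\otimes[v_{(\phi_j,\dots,\phi_m)}]$. For $\phi=\phi(\pi l\rho^{-j}/2)$, the operator $P_m\Pi_{j,l}|_{V_m}$ is a nonnegative multiple of this average.

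The function $\xi_{j,l}$ has mean zero in the digit $u_j$. So $\Pi_{j,l}$ vanishes on $V_{j-1}$, and $A$ vanishes on $V_n$. Let $\Delta_j=P_j-P_{j-1}$, the projection onto $V_{j-1}\otimes u_j$. By \eqref{digit}, $\|\Delta_jf\|\le\sum_l|c_l|\,\|\Pi_{j,l}f\|$. The Cauchy--Schwarz inequality gives $I-P_n\le(\sum|c_l|)A$.

On the other hand, $\xi_{j,l}$ is uniformly within $C|l|\rho^k$ of a function in $V_{j+k-1}$, for every $k\ge0$. Therefore
\[
\|\Pi_{j,l}f\|\le C|l|\sum_{k\ge0}\rho^k\|\Delta_{j+k}f\|,
\]
and $\sum_j\|\Pi_{j,l}f\|^2\le4C^2l^2\|f\|^2$. Thus $\|A\|\le4C^2\sum|c_l|l^2$. A multiple of $A$ has the required property.
\qed

For $\phi,\psi\in\T^m$ we have $2^m\ip{v_\phi}{v_\psi}^2=R(\phi-\psi)$, where $R$ is the Riesz product
\[
R(\phi)=\prod_{j=1}^m(1+\cos\phi_j).
\]
The next lemma says that a random walk on $X_m$ with these transition densities forgets its starting point {\it exactly} after three steps, provided that the middle step is suitably weighted. The weight is
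\[
w_{\alpha,\phi}(\psi)=\prod_{j=1}^m\big(1-\cos(2\psi_j-\phi_j-\alpha_j)\big).
\]

\begin{La}\label{forget}
There are a finite set $Y\subset X_m$ and a probability vector $(p_\phi)_{\phi\in Y}$ such that, for all $\alpha,\phi,\gamma\in Y$,
\begin{gather}
\sum_{\psi\in Y}2^mp_\psi[v_\psi]=\sum_{\psi\in Y}2^mp_\psi w_{\alpha,\phi}(\psi)[v_\ps i]=I,\label{tight}
\end{gather}
and
\begin{equation}\label{erase}
\sum_{\phi,\psi\in Y}p_\phi p_\psi\,R(\phi-\alpha)\,R(\psi-\phi)\,w_{\alpha,\phi}(\psi)\,R(\gamma-\psi)=1.
\end{equation}
\end{La}

{\bf Proof:} By Carath\'eodory's theorem, some finitely supported probability measure on $X_m$ agrees with Haar measure on the trigonometric polynomials of degree at most $4$ in each variable. So we may replace the sums by integrals over $X_m$. Then \eqref{tight} follows from \eqref{three-deg}.

Expand the four factors of \eqref{erase}. Up to constants their monomials are
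\[
e^{ia\cdot\phi},\qquad e^{ib\cdot(\psi-\phi)},\qquad e^{ic\cdot(2\psi-\phi)},\qquad e^{id\cdot\psi},
\]
with $a,b,c,d\in\{0,\pm1\}^m$. The product has nonzero integral over $X_m\times X_m$ exactly when $a-b-c$ and $b+2c+d$ annihilate $X_m$. Equivalently, $a-b-c$ and $a+c+d$ do. These two vectors have entries of modulus at most $3$, so by (A2) both must be zero. We may therefore integrate over $\T^m\times\T^m$, and it is enough to treat one coordinate.

In one coordinate, $(1+\cos(\psi-\phi))(1-\cos(2\psi-\phi-\alpha))$ is a probability density in $\psi$. The mean of $e^{i\psi}$ under it is $\frac12e^{i\phi}-\frac14e^{i\alpha}$. This has integral zero against $1+\cos(\phi-\alpha)$. So the mean of $1+\cos(\gamma-\psi)$ is $1$.
\qed

A {\it gate} is an operator in $Q_k$ which is diagonal, with eigenvalues in $\{0,\pm1\}$, in some orthonormal basis of real product vectors. Coordinate projections are gates. Here is a second class. Divide the bits into control bits and target bits, and apply to each target bit a real reflection or the identity, chosen as an arbitrary function of the word in the control bits. In particular one gate can write any function of the control word into target bits which are zero, or erase it from them.

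\begin{La}\label{circuit}
Let $S$ be a nonempty set of words of length $r$, and let $\Pi$ be a real orthogonal projection in $\ell_2(S)\subset Q_r$. After further bits in the state $\ket0$ are adjoined, there are gates $D_1,\dots,D_8$ such that $D_1$ is the projection onto $\ell_2(S)$ and
\[
(D_8\cdots D_1)^*(D_8\cdots D_1)=\tfrac14\Pi D_1.
\]
\end{La}

{\bf Proof:} We use Krivine's device \cite{Kri}. The operator norm is submultiplicative for entrywise products, so the matrix $\big(\sin(\pi\Pi_{x'x}/4)\big)_{x',x\in S}$ has norm at most $\sinh(\pi/4)<1$. It is therefore the cross-covariance of two jointly Gaussian standard vectors $\xi',\xi\in\R^S$. Encode their signs as $a',a\in\{0,1\}^S$. Each of $a,a'$ is uniformly distributed, and the arcsine formula for Gaussian signs gives
\begin{equation}\label{sign}
E\big[(-1)^{a'_{x'}+a_x}\big]=\tfrac12\Pi_{x'x}.
\end{equation}
By Birkhoff's theorem on doubly stochastic matrices, $(a,a')$ has the law of $(a,\pi_z(a))$, where $\pi_z$ is a random permutation of $\{0,1\}^S$ independent of $a$. We can take $z$ to be a finite string of independent biased bits, the permutation being selected by the position of the first $1$. Let $\mu(z)$ be the probability of $z$.

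We use four groups of bits and write words as $\ket{x,a,z,a'}$. For $x\in S$ let $\delta_x\in\{0,1\}^S$ be the indicator of $x$. Let $U$ be the tensor product of reflections which sends the zero word to $\sum_z\sqrt{\mu(z)}\ket z$. The Hadamard transform, with matrix $2^{-|S|/2}(-1)^{a\cdot b}$, is also a tensor product of reflections.

The gate $D_2$ writes $\delta_x$ in the second group, and $D_3$ erases $x$. The gate $D_4$ is the Hadamard transform on the second group and $U$ on the third. Next $D_5$ writes $\pi_z(a)$ in the fourth group. Then $D_6$ erases $a$, which is a function of $z$ and $\pi_z(a)$. Together these gates give
\[
\ket{x,0,0,0}\longmapsto2^{-|S|/2}\sum_{a,z}(-1)^{a_x}\sqrt{\mu(z)}\,\ket{0,0,z,\pi_z(a)}.
\]
Let $D_7$ be $U$ on the third group and the Hadamard transform on the fourth. By \eqref{sign}, the resulting coefficient of $\ket{0,0,0,\delta_{x'}}$ is $\frac12\Pi_{x'x}$. Let $D_8$ be the projection onto the span of these words.
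\qed

\section{An operator with a prescribed kernel}\label{kernel}

For a subspace $G$ we write $P_G$ for the orthogonal projection onto it.

\begin{Pn}\label{clock}
Let $n<m$, let $V_m\ominus V_n=F\oplus G$ be an orthogonal decomposition into real subspaces, and let $0<\ep\le1$. There are $k$ and $B\in\mathcal C_{m,k}$ such that:

$(a)$ $\|B\|\le28C_0$ and $B$ vanishes on $V_n$;

$(b)$ $\ep^2P_G\le81B$ on $V_m\otimes Q_k$;

$(c)$ every $f\in F$ is within $4\ep\|f\|$ of $\ker B$.
\end{Pn}

{\bf Proof:} We first construct the transfer to the memory, and then a quadratic form which expresses that the transfer and the test have been carried out.

STEP 1: {\it There are isometries
\[
A_i:V_m\otimes\ell_2(Y^{i-1})\to V_m\otimes\ell_2(Y^i),\qquad1\le i\le4,
\]
and a real projection $\Pi$ in $\ell_2(Y^4)$, such that $\Psi=A_4A_3A_2A_1$ satisfies}
\begin{equation}\label{intertwine}
(I\otimes\Pi)\Psi=\Psi P_G.
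\end{equation}

Here $Y$ is the set of Lemma \ref{forget} and $Y^0=\{\emptyset\}$. For a path $y=(y_1,\dots,y_i)\in Y^i$ let $y^-=(y_1,\dots,y_{i-1})$. Put
\[
\omega_y=2^mp_{y_i}\quad(i=1,2,4),\qquad\omega_y=2^mp_{y_3}w_{y_1,y_2}(y_3)\quad(i=3),
\]
and $(A_ig)_y=\sqrt{\omega_y}\,[v_{y_i}]g_{y^-}$. By \eqref{tight}, each $A_i$ is an isometry.

The component of $\Psi f$ at $(\alpha,\phi,\psi,\gamma)$ is $(J_\gamma f)(\alpha,\phi,\psi)\,v_\gamma$, where $J_\gamma:V_m\to\ell_2(Y^3)$ has a real matrix. The squared modulus of this coefficient is
\[
p_\gamma\cdot2^mp_\alpha|\ip f{v_\alpha}|^2\cdot p_\phi p_\psi R(\phi-\alpha)R(\psi-\phi)w_{\alpha,\phi}(\psi)R(\gamma-\psi).
\]
Sum over $\phi,\psi$ by \eqref{erase} and then over $\alpha$ by \eqref{tight}. This gives $\|J_\gamma f\|^2=p_\gamma\|f\|^2$, so each $J_\gamma$ preserves orthogonality. Let $\Pi$ be the direct sum over $\gamma$ of the projections onto $J_\gamma G$. Then \eqref{intertwine} holds.

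STEP 2: {\it Definition of $B$.}

Take one bit for every path of length $0,\dots,4$. Encode a path $y$ by the word $\ket y$ whose ones are at the initial segments of $y$, including $\emptyset$ and $y$. Then $\ket y$ and $\ket{y^-}$ differ in one bit, and so do $\ket\emptyset$ and the zero word. Apply Lemma \ref{circuit} to $\Pi$, with $S$ the set of words encoding $Y^4$. Finally adjoin eight clock bits. At {\it time} $j$, $0\le j\le8$, these form the word $1^j0^{8-j}$. Let $k$ be the total number of bits.

For $g\in V_m\otimes Q_k$ let $g^{(j)}$ be the coefficient of the clock word of time $j$. Let $g_*\in V_m$ be the coefficient of the zero word. Let $g_y\in V_m$ be the coefficient of $\ket y$, with all the adjoined bits zero, and put $g_i=(g_y)_{y\in Y^i}$. Define
\[
\begin{split}
q(g)={}&\|(I-P_n)(g_\emptyset-\ep g_*)\|^2+\sum_{i=1}^4\|g_i-A_ig_{i-1}\|^2\\
&+\sum_{j=1}^8\|g^{(j)}-(I\otimes D_j)g^{(j-1)}\|^2+\|g^{(8)}\|^2.
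\end{split}
\]
Each of these fourteen terms is at most $2\|g\|^2$.

We claim that $q$ is a sum of forms $\ip{(P\otimes[x])g}g$, with $P$ from the list \eqref{list} and $x$ a real product vector. Indeed, any real combination of two words which differ in one bit is a product vector. This settles the first term. It also settles the next four, because
\[
\|g_y-\sqrt{\omega_y}[v_{y_i}]g_{y^-}\|^2=\|(I-[v_{y_i}])g_y\|^2+\|[v_{y_i}](g_y-\sqrt{\omega_y}g_{y^-})\|^2.
\]
For the term containing $D_j$, expand in a product eigenbasis of $D_j$ and note that consecutive clock words differ in one bit. For the last term use the standard basis.

Replace each $P$ by the operator given by Lemma \ref{frame}. We obtain $B\in\mathcal C_{m,k}$ with
\[
q(g)\le\ip{Bg}g\le C_0\,q(g).
\]
This gives $(a)$.

STEP 3: {\it $(b)$ and $(c)$ hold.}

The gates are contractions. By telescoping and the Cauchy--Schwarz inequality,
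\[
\tfrac12\|(I\otimes\Pi)g_4\|=\|(I\otimes D_8\cdots D_1)g^{(0)}\|\le3\sqrt{q(g)},
\]
and likewise $\|g_4-\Psi g_\emptyset\|\le2\sqrt{q(g)}$. By \eqref{intertwine}, $\|P_Gg_\emptyset\|\le8\sqrt{q(g)}$. Since $G\perp V_n$, the first term of $q$ now gives $\ep\|P_Gg_*\|\le9\sqrt{q(g)}$. This is $(b)$.

For $f\in F$ put $g_*=f$, $g_\emptyset=\ep f$, $g_i=A_ig_{i-1}$ and $g^{(j)}=(I\otimes D_j)g^{(j-1)}$, with all other components zero. By \eqref{intertwine}, $g^{(8)}=0$. So $q(g)=0$ and $Bg=0$. Since $D_1$ keeps only $g_4$, the vector $g-f$ is an orthogonal sum of thirteen vectors of norm at most $\ep\|f\|$.
\qed

\section{Construction of the Riesz basis}\label{proofs}

\begin{Pn}\label{block}
For $0<\ep\le1$ there is a constant $C_1$, depending only on $\ep$ and $C_0$, with the following property. Let $n<m$, let $V_m\ominus V_n=F\oplus G$ be an orthogonal decomposition into real subspaces, and let $\eta>0$. Then there is a finite $C_1$-Riesz family $(e_\lambda)_{\lambda\in\Gamma}$ such that $\sum_{\lambda\in\Gamma}\|P_ne_\lambda\|^2\le\eta$, and whose span $M$ satisfies
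\[
\|(I-P_M)P_G\|\le\ep,\qquad\|P_MP_F\|\le5\ep.
\]
\end{Pn}

{\bf Proof:} Take $B$ from Proposition \ref{clock}. For a small $\eta'<1$, Proposition \ref{realize} gives $\iota$ and $T$ with $\|T\iota-\iota B\|\le\eta'$ and $\|T\|\le b$, where $b=28C_0+1$. Put $s=\ep^4/81$ and $\delta=\ep s/(4b)$. Apply Proposition \ref{extract} to $T/b$ and the range of $\iota$, with error $\eta'$. Let $C_1=C(\delta)$. This constant does not depend on $\eta'$.

Let $g\in G$ be a unit vector and $z=(B+s)^{-1}g$. Then $\|z\|\le1/s$. By $(b)$ of Proposition \ref{clock},
\[
\begin{split}
\|g-Bz\|^2&\le s^2\|(B+s)^{-1}P_G(B+s)^{-1}\|\\
&\le\frac{81s^2}{\ep^2}\|B(B+s)^{-2}\|\le\frac{81s}{4\ep^2}=\frac{\ep^2}4.
\end{split}
\]
By \eqref{range}, ${\rm dist}(g,M)\le\ep/2+(\eta'+b\delta)/s$. This is at most $\ep$ for small $\eta'$.

For $z\in\ker B$, estimate \eqref{null} gives
\[
C_1^{-2}\|P_M\iota z\|^2\le\ip{S_\Gamma\iota z}{\iota z}\le(C_1+1)\eta'\|z\|^2.
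\]
For small $\eta'$, the bound for $P_MP_F$ follows from this and $(c)$ of Proposition \ref{clock}. The bound for $\sum\|P_ne_\lambda\|^2$ follows by summing over an orthonormal basis of $V_n\subset\ker B$.
\qed

{\bf Proof of Theorem \ref{main}:} Fix $\ep=1/32$ and the corresponding $C_1\ge1$. Choose $\eta_k>0$ with
\begin{equation}\label{etas}
\sum_{k\ge1}2\eta_k\le(100C_1)^{-2}.
\end{equation}

STEP 1: {\it Choice of the frequencies.}

We construct integers $0=n_0<n_1<\cdots$ and orthogonal decompositions into real subspaces
\[
H_k=V_{n_k}\ominus V_{n_{k-1}}=F_k\oplus G_k,
\]
starting with $n_1=1$ and $F_1=\{0\}$. Given $F_k$ and $G_k$, let $\Gamma_k$ be the set which Proposition \ref{block} provides with $\eta=\eta_k$. Choose $n_{k+1}>n_k$ so large that the real vectors
\[
x_\lambda=(P_{n_{k+1}}-P_{n_{k-1}})e_\lambda,\qquad\lambda\in\Gamma_k,
\]
satisfy $\sum_{\lambda\in\Gamma_k}\|x_\lambda-e_\lambda\|^2\le2\eta_k$.

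The linear map $e_\lambda\mapsto x_\lambda$ moves each vector by at most $1/100$ of its norm. So the $x_\lambda$ are $2C_1$-Riesz, and the projections onto the two spans differ by at most $1/99<\ep$. Thus the span $M_k\subset H_k\oplus H_{k+1}$ of the $x_\lambda$ satisfies
\begin{equation}\label{angles}
\|(I-P_{M_k})P_{G_k}\|\le2\ep,\qquad\|P_{M_k}P_{F_k}\|\le6\ep.
\end{equation}
Put $F_{k+1}=P_{H_{k+1}}(M_k\cap G_k^\perp)$ and $G_{k+1}=H_{k+1}\ominus F_{k+1}$.

STEP 2: {\it The function $1$ and all the $x_\lambda$ form a $6C_1$-Riesz basis of $H$.}

We have $M_k=P_{M_k}G_k\oplus(M_k\cap G_k^\perp)$. If $y\in M_k\cap G_k^\perp$, then $y=P_{F_k}y+P_{H_{k+1}}y$, and $\|P_{F_k}y\|\le6\ep\|y\|$ by \eqref{angles}. Hence
\[
L_k(g+P_{H_{k+1}}y)=P_{M_k}g+y,\qquad g\in G_k,\ y\in M_k\cap G_k^\perp,
\]
is a well defined map of $G_k\oplus F_{k+1}$ onto $M_k$, and $\|L_kx-x\|\le8\ep\|x\|$.

The space $H$ is the orthogonal sum of $V_0$ and the spaces $G_k\oplus F_{k+1}$, $k\ge1$. Let $L$ be the identity on $V_0$ and $L_k$ on $G_k\oplus F_{k+1}$. The errors $L_kx-x$ lie in $H_k\oplus H_{k+1}$, so those with indices of the same parity are orthogonal. Therefore $\|L-I\|\le8\sqrt2\,\ep<1/2$, and $L$ is invertible. It follows that $V_0$ and the $M_k$ span $H$. It also follows that the norm of a sum of vectors, one from each of these spaces, is within a factor $3$ of the $\ell_2$ sum of their norms. This proves the step.

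STEP 3: {\it The set $\Lambda=\{0\}\cup\bigcup_k\Gamma_k$ gives a Riesz basis.}

By Step 2 and \eqref{etas}, the operator which fixes $1=e_0$ and sends each $x_\lambda$ to $e_\lambda$ differs from the identity by at most $6/100$ in norm. So it is invertible.

STEP 4: {\it The last assertion of the theorem.}

Assume (A1), and let a nonzero polynomial with coefficients in $\{0,\pm1,\pm2,\pm3\}$ vanish at $\rho$. Its lowest coefficient has modulus at least $2$. Hence $2<3\rho/(1-\rho)$, that is, $\rho>2/5$. If $\rho=a/b<1/2$ in lowest terms, then $a\ge2$ by (A1), so $b\ge5$. But $b$ divides the highest coefficient, which is impossible.
\qed

{\bf Proof of Theorem \ref{rational}:} A Riesz basis is a frame, so $(i)$ implies $(ii)$. The results of \cite{DLT,FSW} and \cite{WT,Wang} quoted in the introduction show that $(ii)$ implies $(iii)$. Assume $(iii)$. If $1/\rho$ is an even integer there is an orthonormal basis, by \cite{JP} or, when $\rho=1/2$, by classical Fourier series. Otherwise $\rho<1/2$ and neither of the rational numbers $\rho$, $1/\rho$ is an integer. So (A1) holds and Theorem \ref{main} applies.
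\qed

\section{Expansions of the processes $W_\sigma$ and $X_\sigma$}\label{process}

Let $W_\sigma$ be the real centered Gaussian process with covariance $\widehat\sigma(t-s)$. Its mean-square integral $X_\sigma(t)=\int_0^tW_\sigma(s)\,ds$ is the stationary increment process of \cite{AJL}. Formula \eqref{AJL} extends as follows.

\begin{Tm}
Let $\rho$ satisfy $(iii)$ of Theorem \ref{rational} or the hypotheses of Theorem \ref{main}. There is a countable set $\Lambda\subset\R$ such that the matrix $\Sigma=(\widehat\sigma(\lambda-\lambda'))$ is bounded and boundedly invertible in $\ell_2(\Lambda)$, the vector $b(t)=(\widehat\sigma(t-\lambda))_\lambda$ belongs to $\ell_2(\Lambda)$, and
\[
W_\sigma(t)=\sum_{\lambda\in\Lambda}\big(\Sigma^{-1}b(t)\big)_\lambda W_\sigma(\lambda),\qquad t\in\R.
\]
The variables $Z_\lambda=\sum_{\lambda'}(\Sigma^{-1/2})_{\lambda\lambda'}W_\sigma(\lambda')$ are independent and standard Gaussian, and
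\[
X_\sigma(t)=\sum_{\lambda\in\Lambda}\Big(\int_0^t\big(\Sigma^{-1/2}b(s)\big)_\lambda\,ds\Big)Z_\lambda.
\]
All these series converge unconditionally in mean square. For the remaining rational $\rho\in(0,1)$ there is no such set $\Lambda$.
\end{Tm}

{\bf Proof:} The map $e_t\mapsto W_\sigma(t)$ extends to a unitary operator from $\mathbf L_2(d\sigma)$ onto the closed complex span of the process. If $(e_\lambda)$ is a Riesz basis, then $Uc=\sum c_\lambda W_\sigma(\lambda)$ is an isomorphism of $\ell_2(\Lambda)$ onto this span, with $U^*U=\Sigma$ and $U^*W_\sigma(t)=b(t)$. This gives the first formula.

The operator $U\Sigma^{-1/2}$ is unitary. So the real, jointly Gaussian variables $Z_\lambda$ form an orthonormal basis, in which $W_\sigma(t)$ has coordinates $\Sigma^{-1/2}b(t)$. Integration gives the second formula. Conversely, the properties of $\Sigma$ and the first formula say that $(e_\lambda)$ is a Riesz basis, so the last assertion follows from Theorem \ref{rational}.
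\qed

\section{Concluding remarks}

{\bf 1.} The Riesz constant in Theorem \ref{main} depends on $\rho$ only through $C_0$. In Lemma \ref{frame} one function $\Phi$ serves for all $\rho\le2/5$. So the rational ratios near $1/3$, other than $1/3$ itself, have Riesz bases with a common constant, while $\sigma_{1/3}$ has no Fourier frame.

{\bf 2.} The proof gives no formula for $\Lambda$, because Lemma \ref{small} rests on compactness and on \cite{MSS}. It would be interesting to find an explicit basis for $\sigma_{2/5}$.

{\bf 3.} We have not classified all algebraic ratios. Theorem \ref{main} leaves out the case where $\rho$ or $1/\rho$ is an algebraic integer, and the numbers in $(2/5,1/2)$ for which (A2) fails. The assumption on $1/\rho$ cannot simply be dropped, since \cite{FSW} excludes frames whenever a power of $1/\rho$ is an odd integer. We do not know whether the other two assumptions are needed, nor whether $(i)$ and $(ii)$ of Theorem \ref{rational} are equivalent for every $\rho$.

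\begin{thebibliography}{99}

\bibitem{AJL} D. Alpay, P. Jorgensen and D. Levanony, {\it A class of Gaussian processes with fractional spectral measures}, J. Funct. Anal. 261 (2011), 507--541.

\bibitem{Dai} X.-R. Dai, {\it When does a Bernoulli convolution admit a spectrum?}, Adv. Math. 231 (2012), 1681--1693.

\bibitem{DLT} J. de Dios Pont, L. Liehr and M. A. Taylor, {\it Cantor measures with odd base do not admit Fourier frames}, arXiv:2607.08656.

\bibitem{DEL} D. E. Dutkay, S. Emami and C.-K. Lai, {\it Existence and exactness of exponential Riesz sequences and frames for fractal measures}, J. Anal. Math. 143 (2021), 289--311.

\bibitem{EKM} M. Elekes, T. Keleti and A. M\'ath\'e, {\it Self-similar and self-affine sets: measure of the intersection of two copies}, Ergodic Theory Dynam. Systems 30 (2010), 399--440.

\bibitem{FY} D.-J. Feng and T.-H. Yi, {\it On the Rajchman property of homogeneous self-affine measures}, arXiv:2609.23474.

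\bibitem{FSW} X.-Y. Fu, Z.-J. Song and W.-J. Wang, {\it A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions}, arXiv:2607.10547.

\bibitem{HLL} X.-G. He, C.-K. Lai and K.-S. Lau, {\it Exponential spectra in $L^2(\mu)$}, Appl. Comput. Harmon. Anal. 34 (2013), 327--338.

\bibitem{HL} T.-Y. Hu and K.-S. Lau, {\it Spectral property of the Bernoulli convolutions}, Adv. Math. 219 (2008), 554--567.

\bibitem{JP} P. E. T. Jorgensen and S. Pedersen, {\it Dense analytic subspaces in fractal $L^2$-spaces}, J. Anal. Math. 75 (1998), 185--228.

\bibitem{KSV} A. Yu. Kitaev, A. H. Shen and M. N. Vyalyi, {\it Classical and Quantum Computation}, Amer. Math. Soc., 2002.

\bibitem{KNO} G. Kozma, S. Nitzan and A. Olevskii, {\it A set with no Riesz basis of exponentials}, Rev. Mat. Iberoam. 39 (2023), 2007--2016.

\bibitem{Kri} J.-L. Krivine, {\it Constantes de Grothendieck et fonctions de type positif sur les sph\`eres}, Adv. Math. 31 (1979), 16--30.

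\bibitem{LW} C.-K. Lai and Y. Wang, {\it Non-spectral fractal measures with Fourier frames}, J. Fractal Geom. 4 (2017), 305--327.

\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, {\it Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015), 327--350.

\bibitem{NSY} B. Nehoran, J. Slote and H. Yuen, {\it All unitaries have constant depth quantum circuits}, arXiv:2609.40351.

\bibitem{NOU} S. Nitzan, A. Olevskii and A. Ulanovskii, {\it Exponential frames on unbounded sets}, Proc. Amer. Math. Soc. 144 (2016), 109--118.

\bibitem{OC} J. Ortega-Cerd\`a, {\it There are no Riesz bases of exponentials in balls and triangles}, arXiv:2609.18426.

\bibitem{Sal} R. Salem, {\it Algebraic Numbers and Fourier Analysis}, Heath, Boston, 1963.

\bibitem{Str} R. S. Strichartz, {\it Mock Fourier series and transforms associated with certain Cantor measures}, J. Anal. Math. 81 (2000), 209--238.

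\bibitem{Wan} Z. Wan, {\it Sets with no Riesz bases of exponentials}, arXiv:2609.16674.

\bibitem{Wang} W.-J. Wang, {\it Frame measure rigidity and fiber entropy for homogeneous self-similar measures}, arXiv:2611.14002.

\bibitem{WT} Z. Wang and W. Tang, {\it Entropy and frame measures for self-similar measures}, arXiv:2611.09190.

\end{thebibliography}
\end{document}
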